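\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fP}{\mathfrak P}
\newcommand{\la}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
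\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Runge approximation for harmonic maps]
{Runge approximation and the Calabi--Yau property for harmonic maps into symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Runge's theorem, with interpolation and control of the homotopy class, for harmonic maps from an arbitrary open Riemann surface into $\U(n)$, or into any compact symmetric space with connected isotropy group. In dimension at least three the same holds for conformal minimal immersions, and the approximating surfaces can be taken to be complete. We also show that, in such symmetric spaces and in their non-compact counterparts, every compact bordered minimal surface is a uniform limit of complete ones. The proofs rest on a solution of the monodromy problem of the loop group method on open surfaces.
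\end{abstract}

\maketitle

\section{Summary of results}\label{sec:summary}

Let $M$ be an open Riemann surface, and let $N$ be $\U(n)$ or any compact symmetric space with connected isotropy group. We show that a harmonic map into $N$, given near a compact subset of $M$ without holes, can be approximated by harmonic maps defined on the whole of $M$. These can be chosen in any compatible homotopy class and with prescribed values on a discrete set, see Theorem \ref{th:runge}. There is no restriction on the topology or the conformal type of $M$, or on the uniton number. If $\dim N\ge3$, the same is true of conformal minimal immersions, and the approximating immersions can be made complete.

Our second main result, Theorem \ref{th:CY}, holds in symmetric spaces of compact and non-compact type alike. It says that every compact minimal surface with analytic boundary is a uniform limit of complete minimal surfaces with the same conformal structure. In particular, every ball in $S^3$ or in hyperbolic space $H^3$ contains complete minimal surfaces of every bordered conformal type (Corollary \ref{cor:ball}).

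Both theorems depend on Proposition \ref{prop:correct}, which corrects the monodromy of a holomorphic potential. In \S\ref{subsec:cmc} we adapt it to obtain Runge's theorem for surfaces of non-zero constant mean curvature in $\R^3$.

\section{Introduction and Preliminaries}\label{sec:intro}

A map from a Riemann surface into a Riemannian manifold is \emph{harmonic} if it is critical for the Dirichlet integral under compactly supported variations. By a \emph{minimal immersion} we mean a conformal harmonic immersion; it is \emph{complete} if the metric it induces is complete. Throughout, $M$ is an \emph{open} Riemann surface, that is, a connected and non-compact one. A compact set $L\subset M$ is \emph{Runge} if $M\setminus L$ has no relatively compact component. `Near $L$' means `on a neighbourhood of $L$'.

Our targets are the following. Let $G^\C\subset\GL(n,\C)$ be a connected reductive group, $G$ a connected real form of it, and $\sigma$ a holomorphic involution of $G^\C$ which preserves $G$. Suppose that the identity component $K$ of $G^\sigma$ is compact. By a \emph{symmetric space} we shall always mean such a quotient $N=G/K$ with a $G$-invariant metric, and we call it \emph{compact} when $G$ is compact. Every simply connected Riemannian symmetric space is of this form. So is every compact connected Lie group with a bi-invariant metric, in particular $\U(n)$. We write $o=K\in N$, and $\fg=\fk\oplus\fm$ for the eigenspace decomposition of $\sigma$. A bar denotes conjugation with respect to $\fg$, and $\ip{\,}{\,}$ is the complex bilinear extension of the metric to $\fm^\C$. We put $\|v\|^2=2\ip v{\bar v}$. To measure the $C^k$-distance between maps we fix a proper embedding of $N$ in a Euclidean space.

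Let $\vp$ be a smooth map of a Riemann surface into $N$, and $F_1$ a \emph{frame}, i.e., a lift of $\vp$ to $G$. Write $F_1^{-1}dF_1=\beta+\alpha+\bar\beta$, where $\alpha$ is $\fk$-valued and $\beta$ is an $\fm^\C$-valued form of type $(1,0)$. Then $\vp$ is harmonic if and only if
\begin{equation}\label{omega}
\omega=\la^{-1}\beta+\alpha+\la\bar\beta
\end{equation}
satisfies the Maurer--Cartan equation for every $\la\in S^1$, see \cite{uhlenbeck,DPW}. It is a conformal immersion if and only if $\ip\beta\beta=0$ and $\beta$ has no zeros; the induced line element is then $\|\beta\|$.

Integrating \eqref{omega} gives a map into a loop group. For $N=\U(n)$ this amounts to Uhlenbeck's extended solution \cite{uhlenbeck} or, in Segal's description \cite{segal}, to a holomorphic family of shift-invariant subspaces of $L^2(S^1,\C^n)$. Dorfmeister, Pedit and Wu \cite{DPW} showed that, on a contractible surface, all harmonic maps into a compact symmetric space come from freely chosen holomorphic $1$-forms, called \emph{potentials}. On such a surface one can approximate a harmonic map simply by approximating its potential.

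On a surface with topology the potential is no longer free. Its monodromy along each closed curve is a loop, which has to be unitary for \emph{all} $\la\in S^1$ and trivial at $\la=1$. These are infinitely many transcendental conditions. They do not arise for maps of finite uniton number, which can be written down from meromorphic functions on any surface \cite{FSW}; see also \cite{PW}. Aleman, Pacheco and Wood \cite{APW} characterized that class by a boundedness condition on the Grassmannian model. They also observed that every open surface carries harmonic maps outside it, namely the compositions of holomorphic functions with vacuum solutions, which take values in flat tori. Beyond such examples, the monodromy conditions have been solved for particular families of surfaces: for instance by dressing \cite{DH}, by explicit unitarization on the thrice-punctured sphere \cite{SKKR}, and by perturbation from degenerate configurations \cite{traizet}.

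For flat targets there is, by contrast, a general theory. Runge's theorem for minimal surfaces in $\R^n$ is due to Alarc\'on and L\'opez \cite{AL} and to Alarc\'on, Forstneri\v c and L\'opez, see \cite{AF,AFL}. Nadirashvili \cite{nadirashvili} answered a question of Calabi and Yau by constructing a complete bounded minimal disc in $\R^3$. It was then shown in \cite{ADFL} that every compact bordered minimal surface in $\R^n$ is a uniform limit of complete ones; this is the \emph{Calabi--Yau property}. In curved spaces, such results have been obtained for classes of surfaces which come from holomorphic curves in a finite-dimensional manifold. Examples are superminimal surfaces in $S^4$ \cite{AFLar} and in self-dual Einstein four-manifolds \cite{forstneric}, and surfaces of mean curvature one in $H^3$ \cite{AF2}. General minimal surfaces in $S^3$ or $H^3$, and general harmonic maps into $S^2$ or $\U(n)$, have no such description, and we know of no earlier theorems of this kind for them.

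The purpose of this paper is to establish these theorems. We encode the monodromy conditions as the existence of a parallel section of a bundle whose fibre $Y$ is an infinite-dimensional real homogeneous space. The key point, Lemma \ref{lem:onto}, is that the variations of the potential at a \emph{single} point already fill the tangent space of $Y$. This allows us to correct the monodromy after any small perturbation. The correction is an infinite-dimensional version of the period dominating sprays of \cite{AF}; the idea of using the positive Fourier modes of the potential to restore unitarity is taken from Traizet \cite{traizet}.

To obtain completeness we add to the potential a term which oscillates rapidly near the boundary, and we average the resulting non-commutative differential equation. This follows the Riemann--Hilbert method of \cite{AF2,ADFL}. The use of high powers of a bounded function goes back to Jones \cite{jones}, and the use of Pythagoras' theorem to \cite{nadirashvili}. Unlike \cite{ADFL,forstneric}, we do not claim that the boundary curves of our complete surfaces are Jordan curves.

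We shall use four classical results. Call a compact set $S\subset M$ \emph{admissible} if it is the union of a smoothly bounded compact domain $S_0$, possibly disconnected, and finitely many disjoint smooth arcs which meet $S_0$ transversally and exactly in their endpoints. A \emph{graph} is a finite embedded graph with piecewise smooth edges.

\begin{enumerate}
\item[(R1)] Let $S\subset M$ be an admissible set or a graph, and let $P\subset M\setminus S$ be a finite set which meets every relatively compact component of $M\setminus S$. Every continuous function on $S$ which is holomorphic in the interior of $S$ is a uniform limit on $S$ of meromorphic functions on $M$ with poles only in $P$ (Runge--Mergelyan, see \cite[\S1.12]{AFL}).
\item[(R2)] Let $S$ be an admissible set which is a deformation retract of $M$, and $A$ a complex manifold on which a complex Lie group acts transitively. Every smooth map $S\to A$ which is holomorphic near $S_0$ is a uniform limit on $S$ of holomorphic maps $M\to A$ (Mergelyan and Oka--Grauert, see \cite[\S1.13]{AFL}).
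\item[(R3)] A holomorphic principal bundle over an open Riemann surface, whose structure group is a connected complex Banach Lie group, is holomorphically trivial \cite{bungart}.
\item[(R4)] There is a holomorphic function on $M$ without critical points \cite{GN}. If $D\Subset M$ is a connected domain with real analytic boundary, there is a function $\tau$, holomorphic near $\ov D$, with $|\tau|<1$ on $D$ and $|\tau|=1$, $d\tau\neq0$ on $\pa D$ \cite{ahlfors}.
\end{enumerate}

We fix a nowhere vanishing holomorphic $1$-form $\theta$ on $M$. Note that a compact deformation retract of an open surface is Runge in it.

\section{The approximation theorems}

We first reformulate the loop group method so that it takes account of the monodromy. We then give two ways of modifying a potential, and combine them in \S\ref{subsec:theorems}.

\subsection{Closed potentials}\label{subsec:closed}

Let $\cG$ be the identity component of the group of loops $\gamma:S^1\to G^\C$ of Sobolev class $H^2$ with $\gamma(-\la)=\sigma\gamma(\la)$. Its Lie algebra is the Hilbert space of series $\sum Z_j\la^j$ with $Z_j\in\fk^\C$ for even $j$ and $Z_j\in\fm^\C$ for odd $j$. We need the following subgroups:
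\begin{itemize}
\item $\cU$, the loops with values in $G$, and $\cU_1=\{F\in\cU:F(1)=1\}$;
\item $\cP$, the loops $b$ which extend holomorphically to maps of the unit disc into $G^\C$ whose value $b_0$ at $\la=0$ lies in $K^\C=K\exp(i\fk)$.
\end{itemize}
The group $\cP$ is connected, and its Lie algebra $\fP$ consists of the series with $j\ge0$. Put $\cP_*=\{b\in\cP:b_0\in\exp(i\fk)\}$, so that $\cP\cong K\times\cP_*$. Clearly
\begin{equation}\label{sum}
\Lie\cG=\Lie\cU+\fP,\qquad \Lie\cU\cap\fP=\fk .
\end{equation}

\begin{lemma}\label{lem:iwasawa}
Multiplication $\cU\times\cP_*\to\cG$ is a diffeomorphism onto an open set $\cG^\circ$. If $G$ is compact, then $\cG^\circ=\cG$.
\end{lemma}

\begin{proof}
An element of $\cU\cap\cP$ extends by reflection to a holomorphic map on the Riemann sphere, so it is constant. Hence $\cU\cap\cP=G\cap K^\C=K$, and the multiplication map is injective. It is a local diffeomorphism by \eqref{sum}. The last assertion is the Iwasawa decomposition \cite[Theorem 8.1.1]{PS}, \cite[\S2]{DPW}.
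\end{proof}

Evaluation at $\la=1$ identifies $\cU/\cU_1$ with $G$. Set
\[
Y=\cU_1\backslash\cG,\qquad Y^\circ=\cU_1\backslash\cG^\circ\cong G\times\cP_* .
\]
The group $\cG$ acts on $Y$ from the right. The open subset $Y^\circ$ is a real Hilbert manifold, and $Y^\circ=Y$ when $N$ is compact. For $y=\cU_1Fb$ with $F\in\cU$, $b\in\cP$, and for $v\in\fm^\C$, define
\[
\pi(y)=F(1)K\in N,\qquad \|v\|_y=\|\Ad(b_0)v\| .
\]
Neither depends on the choice of $F$ and $b$.

We shall treat two classes of maps at the same time. Let $A$ be \emph{either} $\fm^\C$ \emph{or}, when $\dim N\ge3$, the null cone $\{a\in\fm^\C:a\ne0,\ \ip aa=0\}$. An \emph{$A$-map} is a harmonic map for which $\beta/\theta$ takes values in $A$. Thus it is an arbitrary harmonic map in the first case and a minimal immersion in the second. The set $A$ is invariant under $\C^*$ and $K^\C$. It is an orbit of a complex Lie group of affine maps of $\fm^\C$, namely the translations or $\SO(\fm^\C)$, whose Lie algebra we denote by $\fs$. Moreover,
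\begin{equation}\label{real}
\{v+\bar v:v\in T_aA\}=\fm\qquad\text{for all }a\in A .
\end{equation}
Indeed, for the null cone $T_aA$ is the sum of $\C a$ and the complexified orthogonal complement in $\fm$ of $\{\operatorname{Re}a,\operatorname{Im}a\}$. Put
\[
\cV=\la^{-1}\fm^\C\oplus\fP,\qquad \cA=\{\la^{-1}a+p:\ a\in A,\ p\in\fP\}\subset\cV .
\]
For $b\in\cP$, the operator $\Ad(b)$ preserves $\cV$ and $\cA$, and it acts on the coefficient of $\la^{-1}$ by $\Ad(b_0)$.

Given a path $c$ in $M$ and a continuous $\cV$-valued function $\xi$ along it, solve $g^{-1}dg=\xi\theta$ along $c$ with initial value $1$, and let $T_c(\xi)\in\cG$ be the final value. A $Y$-valued function $y$ is \emph{$\xi$-parallel} if $y(z')=y(z)T_c(\xi)$ for every path $c$, from $z$ to $z'$ say, in its domain. We abbreviate this to $dy=y\cdot\xi\theta$.

\begin{definition}
A \emph{closed potential} on an open subset of $M$ is a pair $(\xi,y)$, where $\xi=\la^{-1}a+p$ is a holomorphic map into $\cA$ and $y$ is a $\xi$-parallel map into $Y^\circ$. On an admissible set or a graph we use the same definition, with $\xi$ continuous and holomorphic in the interior.
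\end{definition}

The next result is the representation of \cite{DPW} in this language; for its global form compare \cite{DH} and \cite[\S3.1]{APW}.

\begin{proposition}\label{prop:dpw}
Let $U\subset M$ be open.
\begin{enumerate}
\item[(i)] If $(\xi,y)$ is a closed potential on $U$, then $\vp=\pi\circ y$ is an $A$-map. More precisely, if $y=\cU_1Fb$ locally, where $g=Fb$ solves $g^{-1}dg=\xi\theta$, then $F^{-1}dF$ has the form \eqref{omega} with $\beta=\Ad(b_0)a\,\theta$. In the minimal case the induced line element is therefore $\|a\theta\|_y$.
\item[(ii)] Every $A$-map $\vp:U\to N$ arises in this way.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The form $F^{-1}dF=\Ad(b)\xi\theta-db\,b^{-1}$ equals $\la^{-1}\Ad(b_0)a\,\theta$ modulo $\fP$. Since it has values in $\Lie\cU$, it has the form \eqref{omega}, and it satisfies the Maurer--Cartan equation.

(ii) Since $K$ is connected and $U$ has the homotopy type of a $1$-complex, $\vp$ has a frame $F_1$ on $U$. The local $\cU$-valued solutions of $F^{-1}dF=\omega$ with $F(1)=F_1$ are unique up to left multiplication by $\cU_1$. They therefore define a map $y':U\to Y^\circ$. The $(0,1)$-part $\omega''$ of $\omega$ has values in $\fP$, and the equation $\bar\pa b+\omega''b=0$ has local $\cP$-valued solutions \cite[Appendix]{DPW}. Their ratios form a holomorphic cocycle, so by (R3) there is a solution $b$ on $U$. Put $y=y'b$ and $\xi\theta=\Ad(b^{-1})\omega+b^{-1}db$. This form is flat and of type $(1,0)$, hence holomorphic, and its coefficient of $\la^{-1}$ is $\Ad(b_0^{-1})\beta$. Thus $(\xi,y)$ is a closed potential with $\pi\circ y=\vp$.
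\end{proof}

We record a consequence of the continuous dependence of solutions of linear differential equations. Let $(\xi,y)$ be a closed potential on a connected admissible set $S$. Suppose that $\xi_k\to\xi$ uniformly on $S$, and that $y_k$ is $\xi_k$-parallel and agrees with $y$ at one point. Then $y_k\to y$ uniformly on $S$. If the $\xi_k$ are holomorphic in the interior of $S$, then Cauchy's estimates show that $\pi\circ y_k\to\pi\circ y$ smoothly on compact subsets of the interior.

\subsection{Correction of the monodromy}\label{subsec:correct}

Let $E=\fs\oplus\fP$. For $u=(X,q)\in E$ and $\xi=\la^{-1}a+p\in\cV$, put
\[
u*\xi=\la^{-1}\exp(X)a+p+q .
\]
This depends holomorphically on $(u,\xi)$ and preserves $\cA$. For $\xi\in\cA$, its derivative in $u$ at $u=0$ is a surjection $\ell_\xi$ of $E$ onto $T_\xi\cA=\la^{-1}T_aA\oplus\fP$.

\begin{lemma}\label{lem:onto}
For every $g\in\cG^\circ$ and $\xi\in\cA$ we have
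\[
\Lie\cU_1+\Ad(g)\,T_\xi\cA=\Lie\cG .
\]
\end{lemma}

\begin{proof}
Write $g=Fb$. Since $\Ad(F)$ preserves $\Lie\cU_1$ and $\Ad(b)$ preserves $\cA$, we may take $g=1$. The left-hand side then contains $\fP$. So it contains $\fk$ and the elements $\la^{-1}v+\la\bar v$ with $v\in T_aA$. All of these lie in $\Lie\cU$, and by \eqref{real} their values at $\la=1$ span $\fg$. Hence the left-hand side contains $\Lie\cU$, and the result follows from \eqref{sum}.
\end{proof}

\begin{proposition}\label{prop:correct}
Let $C$ be a graph which is a deformation retract of a connected open set $U\subset M$, and let $(\xi,y)$ be a closed potential on $C$. There are holomorphic functions $h_1,\ldots,h_r$ on $U$ and constants $\kappa,\varepsilon_0>0$ with the following property. If $\xi':U\to\cA$ is holomorphic and $\varepsilon=\sup_C\|\xi'-\xi\|<\varepsilon_0$, then there are $u_1,\ldots,u_r\in E$ with $\|u_j\|\le\kappa\varepsilon$ such that
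\[
\xi''=\Bigl(\sum_jh_ju_j\Bigr)*\xi'
\]
has a parallel map $y'':U\to Y$ which agrees with $y$ at the vertices of $C$.
\end{proposition}

\begin{proof}
Let $c_1,\ldots,c_r$ be the edges of $C$, with $c_i$ running from $v_i$ to $v_i'$. For continuous functions $h_j$ on $C$, consider the map
\[
\Pi(u,\xi')=\Bigl(y(v_i)\,T_{c_i}\bigl((\textstyle\sum_jh_ju_j)*\xi'\bigr)\Bigr)_{i=1}^r .
\]
It is smooth from a neighbourhood of $(0,\xi)$ in $E^r\times C^0(C,\cV)$ into $(Y^\circ)^r$, and $\Pi(0,\xi)=(y(v_i'))_i$.

Lift $y$ along $c_i$ to a solution $g_i$ of $g_i^{-1}dg_i=\xi\theta$. Identify the tangent space of $Y$ at $y(v_i')$ with $\Lie\cG/\Lie\cU_1$ by right translation by $g_i(v_i')$. By variation of constants, the $i$th component of $\pa_u\Pi(0,\xi)$ is
\begin{equation}\label{derivative}
u\longmapsto\sum_j\int_{c_i}\bigl(\Ad(g_i)\,\ell_\xi\,u_j\bigr)\,h_j\theta\qquad\bmod\Lie\cU_1 .
\end{equation}
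Here $\Ad(g_i)\ell_\xi$ is continuous along $c_i$ in the operator norm.

Choose a smooth interior point $z_j$ of $c_j$. Let $h_j$ be supported in a short arc around $z_j$, with $h_j\theta$ a positive measure of mass one on $c_j$. As the arcs shrink, $\pa_u\Pi(0,\xi)$ converges in norm to the direct sum of the operators
\[
u_i\longmapsto\Ad(g_i(z_i))\,\ell_{\xi(z_i)}u_i\qquad\bmod\Lie\cU_1 .
\]
These are onto by Lemma \ref{lem:onto}. Surjectivity is an open condition, so we can fix the $h_j$ so that $\pa_u\Pi(0,\xi)$ is onto. By (R1) it remains onto when the $h_j$ are replaced by suitable holomorphic functions on $U$.

Now restrict $u$ to the real orthogonal complement of the kernel. The implicit function theorem gives a smooth map $\xi'\mapsto u(\xi')$, with $u(\xi)=0$, such that $\Pi(u(\xi'),\xi')=\Pi(0,\xi)$. This equation says that the values of $y$ at the vertices extend to a $\xi''$-parallel map on $C$. Since $\xi''\theta$ is a holomorphic $1$-form, $T_c(\xi'')$ depends only on the homotopy class of $c$. As $C$ is a deformation retract of $U$, the parallel map extends to $U$.
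\end{proof}

When $N$ is compact, every parallel map has values in $Y^\circ$, however far $\xi''$ is from $\xi$ outside $C$. This gives the following extension result.

\begin{proposition}\label{prop:extend}
Let $N$ be compact. Let $S_0$ and $L$ be smoothly bounded compact domains in $M$, where $L$ is connected and $S_0$ is a Runge set, possibly empty, in the interior of $L$. Let $Z$ be a finite subset of the interior of $L$, and $f:M\to N$ a continuous map which is an $A$-map near $S_0$. Then there are $A$-maps defined near $L$ which are homotopic to $f$ on $L$, equal to $f$ on $Z$, and arbitrarily $C^2$-close to $f$ on $S_0$.
\end{proposition}

\begin{proof}
Enlarge $S_0$ slightly, so that the original set lies in its interior and $Z$ misses its boundary. Then add to it small disjoint discs centred at the points of $Z\setminus S_0$, or one disc if $Z$ and $S_0$ are both empty. A constant $\xi\in\cA$ gives an $A$-map on such a disc with any prescribed value at the centre. So, after a homotopy of $f$ supported near the new discs and fixed on $Z$, we may suppose that $f$ is an $A$-map near $S_0$ and that $Z$ lies in the interior of $S_0\ne\emptyset$.

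Every component of $L\setminus S_0$ meets $\pa L$, because $S_0$ is Runge. Hence some neighbourhood $U$ of $L$ has as a deformation retract a connected admissible set $S\subset L$, obtained by attaching arcs to $S_0$.

By Proposition \ref{prop:dpw}, $f$ comes from a closed potential $(\xi,y)$ near $S_0$. We extend this along each arc, parametrized by $s\in[0,1]$, as follows. Suppose that we are given smooth paths $F_1(s)\in G$, $b(s)\in\cP$ and $\beta(s)\in A$ such that $\beta+\bar\beta$ is the $\fm$-part of $F_1^{-1}F_1'$, and let $\alpha$ be the $\fk$-part. Solve $F^{-1}F'=\la^{-1}\beta+\alpha+\la\bar\beta$ in $\cU$ with $F(1)=F_1$. Then $y=\cU_1Fb$ is parallel for
\[
\xi\,\theta(d/ds)=\Ad(b^{-1})(\la^{-1}\beta+\alpha+\la\bar\beta)+b^{-1}b' ,
\]
and this $\xi$ has values in $\cA$. By Proposition \ref{prop:dpw}(i), the given closed potential has this form near $s=0$ and $s=1$. So it is enough to extend the three paths over the whole interval.

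First extend the curve $F_1K$ so that it is homotopic to $f$ relative to its endpoints; in the minimal case choose it to be a regular curve. Its lift $F_1$ extends because $K$ is connected, and $b$ extends because $\cP$ is connected. Finally, $\beta=(v-iw)/2$, where $v$ is the $\fm$-part of $F_1^{-1}F_1'$. If $A=\fm^\C$, the path $w$ in $\fm$ is unconstrained. In the minimal case it must satisfy $w\perp v$ and $|w|=|v|\neq0$, and it extends because $\dim N\ge3$ makes this set of vectors connected.

We now have a closed potential $(\xi,y)$ on $S$, with $\pi\circ y$ homotopic to $f|_S$. The map $\xi=\la^{-1}a+p$ is a uniform limit on $S$ of holomorphic maps $\xi':U\to\cA$. For $a$ this is (R2). For $p$, truncate the Fourier series, which converges uniformly on the compact set $p(S)$, and apply (R1).

Choose a graph $C\subset S$ which is a deformation retract of $S$, and whose vertices lie in the interior of $S_0$ and include $Z$. Proposition \ref{prop:correct} gives closed potentials $(\xi'',y'')$ on $U$, which converge to $(\xi,y)$ uniformly on $S$ as $\xi'\to\xi$. The maps $\pi\circ y''$ have the required properties.
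\end{proof}

\subsection{Pushing the boundary}\label{subsec:push}

In this subsection $N$ is any symmetric space with $\dim N\ge3$, and $A$ is the null cone. Let $d$ be the distance function of $N$.

We first describe a family of small minimal discs. For orthonormal $e_1,e_2\in\fm$, put $\nu=(e_1-ie_2)/2$, so that $\nu\in A$ and $\|\nu\|=1$. For small $w\in\C$, the point
\[
y_\nu(w)=\cU_1\exp(\la^{-1}w\nu)
\]
lies in $Y^\circ$. Since $\la^{-1}w\nu\equiv\la^{-1}w\nu+\la\bar w\bar\nu$ modulo $\fP$, the map $\pi\circ y_\nu$ sends $0$ to $o$ with differential $w\mapsto(\operatorname{Re}w)e_1+(\operatorname{Im}w)e_2$.

Choose $r_0>0$ so that $\varrho_x=d(\cdot,x)^2$ is smooth on the ball of radius $3r_0$ about $x$. By Taylor's theorem and compactness, there are $\delta_0,c_0>0$, \emph{depending only on $N$}, with the following property. Suppose that $0<\delta\le\delta_0$, $d(o,x)\le r_0$, and $|d\varrho_x(e_i)|<\delta$ at $o$ for $i=1,2$. Then, for $|w|\le\delta$,
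\begin{equation}\label{model}
y_\nu(w)\in Y^\circ,\qquad
\varrho_x\bigl(\pi(y_\nu(w))\bigr)<\varrho_x(o)+c_0\delta^2,\qquad
\|\nu\|_{y_\nu(w)}>\tfrac12 .
\end{equation}

Let $D\Subset M$ be a connected domain with real analytic boundary. Fix a point $z_*\in D$ and a finite set $Z\subset D$. For a minimal immersion $\vp$ defined near $\ov D$, let $\dist_\vp(z_*,\pa D)$ denote the distance in the induced metric. The next lemma increases this by an amount of order $\delta$, while the squared distance from a reference map increases only by an amount of order $\delta^2$.

\begin{lemma}\label{lem:push}
Let $\vp$ be a minimal immersion defined near $\ov D$, and $f:\ov D\to N$ a continuous map with $d(\vp,f)\le r_0$. Let $0<\delta\le\delta_0$. For all large $k$ there are minimal immersions $\vp_k$, defined near $\ov D$, such that
\begin{enumerate}
\item[(i)] $\vp_k=\vp$ on $Z$, and $\vp_k\to\vp$ smoothly on compact subsets of $D$;
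\item[(ii)] $d(\vp_k,f)^2\le d(\vp,f)^2+c_0\delta^2$ on $\ov D$;
\item[(iii)] $\dist_{\vp_k}(z_*,\pa D)\ge\dist_\vp(z_*,\pa D)+\delta/5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U$ be a neighbourhood of $\ov D$ which has $\ov D$ as a deformation retract, and on which $\vp$ and the function $\tau$ of (R4) are defined. We may suppose that all the zeros of $\tau$ lie in $D$. Let $(\xi,y)$ be a closed potential for $\vp$ on $U$, with $\xi=\la^{-1}a+p$. Write $y=\cU_1Fb$, where $F_1=F(1)\in G$ and $b\in\cP_*$ are smooth. The function $\chi=\tau\theta/(2\,d\tau)$ is holomorphic and has no zeros near $\pa D$. The proof has four steps.

\smallskip
\emph{1) Choice of the discs.}
For $z\in\pa D$, let $V(z)\in\fm$ be the gradient at $o$ of $\varrho_x$, where $x=F_1(z)^{-1}f(z)$. There are smooth orthonormal fields $e_1,e_2,e_3:\pa D\to\fm$ with $|\ip V{e_i}|<\delta$ for $i=1,2$. To see this, approximate $V$ by a smooth field without zeros and normalize it to get $e_3$. The orthogonal complement of $e_3$ is an orientable bundle over a union of circles, so it is trivial.

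Put $\nu=(e_1-ie_2)/2$. We may further assume that $\ip{\Ad(b_0)a}\nu\ne0$ on $\pa D$. Indeed, $\SO(\fm)$ acts transitively on the projectivized null cone, and a hyperplane cuts this in a set of real codimension two. Since $\pa D$ has dimension one, almost every constant rotation of $(e_1,e_2,e_3)$ has the required property, and we choose one close to the identity.

For $v,w\in\fm^\C$, define
\[
n=\ip vv\,a-2\ip va\,v,\qquad l=\ip na\,w-\ip nw\,a,\qquad
X\eta=\ip\eta l\,n-\ip\eta n\,l .
\]
Then $X\in\mathfrak{so}(\fm^\C)$ is a polynomial in $(v,w,a)$. Since $a$ is null, $\ip nn=\ip nl=0$. Hence, for \emph{all} $v$ and $w$,
\begin{equation}\label{nilpotent}
X^2\eta=-\ip\eta n\ip ll\,n,\qquad X^3=0 .
\end{equation}
On $\pa D$, take $v^0=\Ad(b_0^{-1})\nu$ and $w^0=t\Ad(b_0^{-1})e_3$, where $t$ is a positive function. The corresponding $X^0$ satisfies
\[
(X^0)^2a=-16\,t^2\ip{v^0}a^7\,v^0,
\]
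which is non-zero. We can therefore choose $t$ so that $\frac12\chi(X^0)^2a=\delta\epsilon v^0$ for some continuous function $\epsilon$ with $|\epsilon|=1$. Set
\[
\Xi^0=\Ad(b^{-1})(\la^{-1}\delta\epsilon\nu).
\]
Its coefficient of $\la^{-1}$ is $\delta\epsilon v^0$. So $\Xi^0=\chi\bigl(\frac12\la^{-1}(X^0)^2a+q^0\bigr)$ for a continuous map $q^0:\pa D\to\fP$.

For $|s|\le1$ we have $y\exp(s\Xi^0)=\cU_1F\exp(\la^{-1}s\delta\epsilon\nu)\,b$. Thus, by \eqref{model}, the pair $(\hat y,\Xi)=(y(z),\Xi^0(z))$ satisfies the following for all $z\in\pa D$ and $|s|\le1$:
\begin{equation}\label{open}
\begin{gathered}
y^s:=\hat y\exp(s\Xi)\in Y^\circ,\qquad \|\Xi_{-1}\|_{y^s}>\delta/2,\\
d\bigl(\pi(y^s),f(z)\bigr)^2<d\bigl(\vp(z),f(z)\bigr)^2+c_0\delta^2 .
\end{gathered}
\end{equation}
Here $\Xi_{-1}$ is the coefficient of $\la^{-1}$ in $\Xi$.

Using (R1), and truncating the Fourier series of $q^0$, approximate $v^0,w^0,q^0$ uniformly on $\pa D$ by meromorphic maps $v,w,q$ on $U$ with poles only at the zeros of $\tau$. Let $X$ be the corresponding meromorphic map into $\mathfrak{so}(\fm^\C)$, and put
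\[
\Xi=\chi\bigl(\tfrac12\la^{-1}X^2a+q\bigr).
\]
The conditions \eqref{open} are open. So, if the approximation is good enough and $r<1$ is close enough to $1$, they hold for $(y(z),\Xi(z))$ at every point $z$ of the collar
\[
R=\{z\in\ov D:|\tau(z)|\ge r\}.
\]
We may assume that $d\tau\ne0$ on $R$. By compactness, \eqref{open} then holds with a uniform margin for all $\hat y$ in a uniform neighbourhood of $y(z)$. All these data are now fixed.

\smallskip
\emph{2) The new potentials.}
Put
\[
\xi_k=\la^{-1}\exp\bigl(\sqrt k\,\tau^kX\bigr)a+p+k\,\tau^{2k}q .
\]
For large $k$ this is holomorphic on $U$, and it has values in $\cA$. With $\zeta=\tau^{2k}$ we have $k\tau^{2k}\theta=\chi\,d\zeta$. So \eqref{nilpotent} gives
\begin{equation}\label{expand}
\xi_k\theta=\xi\theta+\sqrt k\,\tau^k\la^{-1}(Xa)\,\theta+\Xi\,d\zeta\qquad\text{on }R .
\end{equation}
On $\ov D$ we have $\xi_k=O(k)$, and on each compact subset of $D$ the difference $\xi_k-\xi$ tends to zero exponentially fast.

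Apply Proposition \ref{prop:correct} to $\xi'=\xi_k$, with a graph $C\subset D$ whose vertices include $Z$. The resulting $u_j$ are exponentially small. Hence the corrected potential $\wt\xi_k$ satisfies
\begin{equation}\label{small}
\wt\xi_k-\xi_k\to0\quad\text{uniformly on }\ov D .
\end{equation}
Let $y_k:U\to Y$ be the corresponding parallel map. It equals $y$ on $Z$, and it converges to $y$ uniformly on compact subsets of $D$.

\smallskip
\emph{3) Averaging.}
On $R$, write $y_k=\hat y_k\,\gamma_k$, where $\gamma_k=\exp(\zeta\Xi)$. We claim that $\hat y_k\to y$ uniformly on $R$. The loops $\gamma_k^{\pm1}$ are uniformly bounded, and $d\hat y_k=\hat y_k\cdot\eta_k$ with
\[
\eta_k=\Ad(\gamma_k)\,\wt\xi_k\theta-d\gamma_k\,\gamma_k^{-1}.
\]
Now $\Ad(\gamma_k)\Xi=\Xi$, while $\Ad(\gamma_k)\xi=\xi+O(|\zeta|)$ and $d\gamma_k\,\gamma_k^{-1}=\Xi\,d\zeta+O(|\zeta|)\,d\tau$. The large terms $\Xi\,d\zeta$ therefore cancel, and \eqref{expand} and \eqref{small} give
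\[
\eta_k=\xi\theta+\bigl(O(\sqrt k\,|\tau|^k)+o(1)\bigr)d\tau
\]
uniformly on $R$.

Each point of $R$ is joined to the curve $|\tau|=r$ by a path on which $\arg\tau$ is constant. Since $\int_r^1\sqrt k\,t^k\,dt\le k^{-1/2}$, the integral of $\|\eta_k-\xi\theta\|$ along these paths tends to zero uniformly. On the curve $|\tau|=r$ we know that $\hat y_k\to y$. The claim now follows from Gronwall's inequality.

\smallskip
\emph{4) Conclusion.}
For large $k$, we can apply \eqref{open} at each point of $R$ with $\hat y=\hat y_k$ and $s=\zeta$, so that $y^s=y_k$. On $\ov D\setminus R$ we have $y_k\to y$ uniformly. Hence $y_k$ has values in $Y^\circ$ on $\ov D$, and so near $\ov D$. The minimal immersions $\vp_k=\pi\circ y_k$ satisfy (i) and (ii).

For (iii), consider the thin layer $R_k=\{z\in\ov D:|\zeta|\ge\frac12\}$. On it we have $|d\zeta|\ge k|d\tau|$. So, by \eqref{expand} and \eqref{small}, the coefficient of $\la^{-1}$ in $\wt\xi_k\theta$ is $(\Xi_{-1}+o(1))\,d\zeta$. By \eqref{open} and Proposition \ref{prop:dpw}(i), the line element of $\vp_k$ is at least $\frac\delta2|d\zeta|$ on $R_k$ for large $k$. Thus every path which crosses $R_k$ has length at least $\delta/4$.

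Choose a compact set $Q\subset D$ such that every path from $z_*$ which leaves $Q$ has $\vp$-length greater than $\dist_\vp(z_*,\pa D)-\delta/40$ before doing so. For large $k$, the set $Q$ is disjoint from $R_k$, and by (i) this part of the path has $\vp_k$-length greater than $\dist_\vp(z_*,\pa D)-\delta/20$. Adding the two estimates gives (iii).
\end{proof}

\begin{proposition}\label{prop:radius}
Let $\vp$ be a minimal immersion defined near $\ov D$. Let $Q\subset D$ be compact and $\varepsilon,\Lambda>0$. There is a minimal immersion $\vp'$, defined near $\ov D$, such that $d(\vp',\vp)\le\varepsilon$ on $\ov D$, $\vp'$ is $\varepsilon$-close to $\vp$ in $C^2$ on $Q$, $\vp'=\vp$ on $Z$, and $\dist_{\vp'}(z_*,\pa D)>\Lambda$.
\end{proposition}

\begin{proof}
We may assume that $\varepsilon\le r_0$. Choose an integer $m$ so large that $\delta=\varepsilon/\sqrt{c_0m}$ satisfies $\delta\le\delta_0$ and $m\delta/5>\Lambda$. Apply Lemma \ref{lem:push} $m$ times, always with $f$ equal to the original map $\vp$. After $j$ steps the squared distance from $\vp$ is at most $jc_0\delta^2\le\varepsilon^2$, so the hypothesis of the lemma holds at each step.
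\end{proof}

\subsection{The theorems}\label{subsec:theorems}

We can now prove our two main results.

\begin{theorem}\label{th:runge}
Let $N$ be a compact symmetric space and $M$ an open Riemann surface. Let $L\subset M$ be a compact Runge set, possibly empty, and $Z\subset M$ a closed discrete set. Let $f:M\to N$ be a continuous map which is harmonic near $L$. For every $\varepsilon>0$ there is a harmonic map $\vp:M\to N$ such that
\begin{enumerate}
\item[(i)] $\vp$ is $\varepsilon$-close to $f$ in $C^2$ on $L$;
\item[(ii)] $\vp=f$ on $Z$;
\item[(iii)] $\vp$ is homotopic to $f$.
\end{enumerate}
If $\dim N\ge3$ and $f$ is a minimal immersion near $L$, then $\vp$ can be chosen to be a complete minimal immersion.
\end{theorem}

\begin{proof}
Let $A$ be $\fm^\C$ for the first assertion and the null cone for the second. Choose a smoothly bounded compact Runge domain $L_0\supset L$ near which $f$ is an $A$-map. Choose an exhaustion $L_1\subset L_2\subset\cdots$ of $M$ by connected compact Runge domains, with $L_{j-1}$ in the interior of $L_j$, whose boundaries are real analytic and miss $Z$. Fix $z_*$ in the interior of $L_1$.

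Starting from $f_0=f$, we construct continuous maps $f_j:M\to N$ which are homotopic to $f$, equal to $f$ on $Z$, and $A$-maps near $L_j$. Given $f_{j-1}$ and $\varepsilon_j>0$, Proposition \ref{prop:extend} provides an $A$-map near $L_j$ which is $\varepsilon_j$-close to $f_{j-1}$ in $C^2$ on $L_{j-1}$, homotopic to it on $L_j$, and equal to it on $Z\cap L_j$. In the minimal case we use Proposition \ref{prop:radius} to arrange in addition that the distance from $z_*$ to $\pa L_j$ exceeds $j$. This modification is uniformly small, so it does not affect the homotopy class. We then extend the map to $f_j$ by a homotopy of $f_{j-1}$ supported near $L_j$.

If the $\varepsilon_j$ are chosen successively small enough, then $f_j$ converges in $C^2$ on compact sets to a harmonic map $\vp$ which satisfies (i) and (ii), and which is homotopic to $f_j$ on $L_j$ for each $j$. So $\vp$ and $f$ are homotopic on every closed curve. Since $M$ has the homotopy type of a $1$-complex and $\pi_1(N)$ is abelian, (iii) follows.

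In the minimal case $\vp$ is conformal, and we can also ensure that its line element is at least half that of $f_j$ on $L_j$. Then $\vp$ is an immersion with $\dist_\vp(z_*,\pa L_j)\ge j/2$ for all $j$, so it is complete.
\end{proof}

\begin{remark}\label{rem:extend}
Any harmonic map defined near $L$ agrees near $L$ with a continuous map on $M$. Indeed, up to homotopy, $M$ is obtained from a small Runge neighbourhood of $L$ by attaching cells of dimension at most one. So the existence of $f$ is no restriction on the map to be approximated.
\end{remark}

\begin{theorem}\label{th:CY}
Let $N$ be a symmetric space, not necessarily compact, with $\dim N\ge3$. Let $D\Subset M$ be a connected domain with real analytic boundary, and $\vp$ a minimal immersion into $N$ defined near $\ov D$. For every $\varepsilon>0$ there is a continuous map $\wt\vp:\ov D\to N$, with $d(\wt\vp,\vp)\le\varepsilon$ on $\ov D$, whose restriction to $D$ is a complete minimal immersion.
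\end{theorem}

\begin{proof}
Put $\vp_0=\vp$ and $Q_0=\{z_*\}$. Given $\vp_{j-1}$ and $Q_{j-1}$, apply Proposition \ref{prop:radius} with $Q=Q_{j-1}$, $\Lambda=j$ and some $\varepsilon_j\le2^{-j}\varepsilon$, to obtain $\vp_j$. Then choose a compact domain $Q_j\subset D$, containing $Q_{j-1}$ in its interior, so large that $\dist_{\vp_j}(z_*,\pa Q_j)>j$. We can arrange that the $Q_j$ exhaust $D$.

The sequence $\vp_j$ converges uniformly on $\ov D$, and in $C^2$ on compact subsets of $D$. Its limit $\wt\vp$ is conformal and harmonic on $D$. If the $\varepsilon_j$ are successively small enough, the line element of $\wt\vp$ is at least half that of $\vp_j$ on $Q_j$. So $\wt\vp$ is a complete immersion on $D$.
\end{proof}

\begin{remark}\label{rem:sharp}
(a) Compactness of $N$ cannot be dropped from Theorem \ref{th:runge}. A minimal surface in $H^n$ has curvature at most $-1$. By the Ahlfors--Schwarz lemma, there is therefore no minimal immersion of $\C$ into $H^n$.

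(b) Theorem \ref{th:runge} also fails for closed surfaces $M$. For instance, all harmonic maps from $S^2$ are weakly conformal, so they cannot approximate a non-conformal harmonic map on a disc.
\end{remark}

\section{Applications}

\subsection{Complete minimal surfaces}

Our first application shows that there is no conformal obstruction to a complete minimal surface passing through given points.

\begin{corollary}\label{cor:dense}
Let $N$ be a compact symmetric space with $\dim N\ge3$, and $(x_j)$ a sequence in $N$. Every continuous map of an open Riemann surface into $N$ is homotopic to a complete minimal immersion whose image contains all the $x_j$. In particular, every open Riemann surface has a complete minimal immersion into $S^3$ with dense image.
\end{corollary}

\begin{proof}
Choose a closed discrete sequence of distinct points $z_j$. Deform the given map near these points so that it sends $z_j$ to $x_j$, and apply Theorem \ref{th:runge} with $L=\emptyset$.
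\end{proof}

\begin{corollary}\label{cor:parabolic}
Let $N$ be as in Corollary \ref{cor:dense}, and let $\vp$ be a minimal immersion into $N$ defined near a smoothly bounded connected compact domain $L$. There is a closed Riemann surface with finitely many punctures which contains $L$ as a deformation retract, and whose complete minimal immersions into $N$ approximate $\vp$ arbitrarily well on $L$.
\end{corollary}

\begin{proof}
Glue a punctured disc to each boundary component of a slightly larger domain. Then apply Theorem \ref{th:runge} and Remark \ref{rem:extend}.
\end{proof}

At the other extreme we have the analogue of Nadirashvili's theorem.

\begin{corollary}\label{cor:ball}
Let $B$ be a non-empty open subset of a locally symmetric Riemannian manifold of dimension at least three, for example a ball in $S^3$ or $H^3$. The interior of every compact connected bordered Riemann surface has a complete minimal immersion into $B$ which extends continuously to the boundary.
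\end{corollary}

\begin{proof}
Shrinking $B$, we may assume that it lies in a simply connected symmetric space and contains $o$. The surface is a domain $D$ with real analytic boundary in an open Riemann surface $M$, namely its double with a point removed. Let $z:M\to\C$ be holomorphic without critical points. For small $t>0$, the map $\pi\circ y_\nu(tz)$, with $y_\nu$ as in \S\ref{subsec:push}, is a minimal immersion near $\ov D$ which sends $\ov D$ into $B$. Now apply Theorem \ref{th:CY}.
\end{proof}

\subsection{Constant mean curvature}\label{subsec:cmc}

A surface of constant mean curvature in $\R^3$ has a harmonic Gauss map. To recover the surface from it, one needs a further closing condition, on the derivative of the monodromy at $\la=1$. Our method also handles this. We measure mean curvature with respect to the unit normal given by the orientation.

\begin{theorem}\label{th:cmc}
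Let $L$ be a compact Runge set in an open Riemann surface $M$. Every conformal immersion into $\R^3$ with mean curvature $1$, defined near $L$, is a $C^2$-limit on $L$ of conformal immersions $M\to\R^3$ with mean curvature $1$.
\end{theorem}

\begin{proof}
Take $N=\SO(3)/\SO(2)$. Identify $\fg$ with $(\R^3,\times)$, so that $\fk=\R e_3$. Write $v\in\fm^\C$ as $v^++v^-$, with $v^\pm\in\C(e_1\mp ie_2)$. Let $A=\{a:a^+\ne0\}$. This set is invariant under $\C^*$ and $K^\C$, and it is an orbit of the affine group $\C^*\times\C$.

For $F\in\cU$, let $\mu\in\R^3$ be the value of $(\pa_tF)F^{-1}$ at $t=0$, where $\la=e^{it}$. Then $F\mapsto(F(1),\mu)$ is a homomorphism onto $\SO(3)\ltimes\R^3$. \emph{Replace $\cU_1$ by its kernel} in the definition of $Y$. For $y=\cU_1Fb$, put
\[
n=F(1)e_3,\qquad x=-\tfrac12(\mu+n);
\]
this is the Sym--Bobenko formula \cite{bobenko}. If $F^{-1}dF$ is given by \eqref{omega}, then $d\mu=F_1(-i\beta+i\bar\beta)$ and $dn=F_1((\beta+\bar\beta)\times e_3)$. Hence
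\begin{equation}\label{sym}
dx=F_1\bigl(i\beta^+-i\,\ov{\beta^+}\bigr),\qquad
dn=-dx+F_1\bigl(i\beta^--i\,\ov{\beta^-}\bigr).
\end{equation}
The last term is anticonformal. So, for a closed potential, $x$ is a conformal immersion with normal $n$ and mean curvature $1$.

Conversely, such an immersion has a harmonic Gauss map $n$, and it satisfies \eqref{sym} for any frame $F_1$ of $n$. In the proof of Proposition \ref{prop:dpw}(ii), choose the local solutions $F$ so that they reproduce both $F_1$ and $x$. This shows that the immersion comes from a closed potential.

We can now repeat the proofs of Propositions \ref{prop:correct} and \ref{prop:extend}, with two changes.

First, the elements of $\fk$ and the loops $\la^{-1}v+\la\bar v$ now span the subspace $\fg\oplus\fm$ of $\Lie\cU/\Lie\cU_1=\fg\ltimes\R^3$. So the sum in Lemma \ref{lem:onto} contains the translations orthogonal to $n$, and it becomes the whole of $\Lie\cG$ when the remaining translations are added. Consequently, two such sums, taken at points of an edge where the normals are not parallel, together span $\Lie\cG$. We therefore use two functions $h_j$ for each edge in \eqref{derivative}, concentrated at two such points. These points exist after a small deformation of the graph, since every edge meets the interior of $S_0$, where $dn$ has no zeros.

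Second, along an attached arc we extend $x$ as a regular curve and $n$ as a unit normal field along it, and then extend $F_1$ and $b$ as before. The equations \eqref{sym} determine $\beta$ along the arc, with $\beta^+\ne0$. Since $(F_1,x)$ determines the class of $F$ modulo $\cU_1$, this extends the closed potential.

The theorem follows by exhausting $M$ as in the proof of Theorem \ref{th:runge}, omitting the use of Proposition \ref{prop:radius}.
\end{proof}

\subsection{The uniton number}

We return finally to $\U(n)$, and write $A^\vp_z=\frac12\vp^{-1}\pa_z\vp$. It is shown in \cite[\S3.4]{APW} that $A^\vp_z$ is nilpotent whenever $\vp$ has finite uniton number. Theorem \ref{th:runge} shows that, on an open surface, such maps are exceptional in every homotopy class. We give the space of harmonic maps the topology of $C^2$-convergence on compact sets.

\begin{corollary}
Let $M$ be an open Riemann surface. The space of harmonic maps $M\to\U(n)$ has an open dense subset which meets every homotopy class and contains no map of finite uniton number.
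\end{corollary}

\begin{proof}
Consider the open set of harmonic maps for which $\tr(A^\vp_z)^2$ is not identically zero. None of these has finite uniton number. Let $f:M\to\U(n)$ be continuous, and harmonic near a smoothly bounded compact Runge domain $L$, which may be empty. Choose a closed coordinate disc $\Delta$ disjoint from $L$. Deform $f$ away from $L$ so that it equals the harmonic map $\exp(i\operatorname{Re}z)I$ near $\Delta$. The set $L\cup\Delta$ is Runge, and $\tr(A^f_z)^2\ne0$ on $\Delta$. So Theorem \ref{th:runge} gives members of our open set which are homotopic to $f$ and approximate it on $L$.
\end{proof}

\end{document}
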